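# The isomorphism problem for virtually solvable groups of finite rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the isomorphism problem is decidable for finitely presented virtually solvable groups of finite Prüfer rank. It is also decidable for finitely generated virtually solvable matrix groups over number fields, whether or not they are finitely presentable. Both results extend Segal's theorem on virtually polycyclic groups. The main new tool is an algorithm that decides whether finitely many $p$-adically definable cosets have a common $S$-integral point.

## 1. Introduction

A group has *finite rank* if, for some $d$, each of its finitely generated subgroups can be generated by $d$ elements. We write $h(G)$ for the Hirsch length of $G$.

### Previous results

Grunewald and Segal [GS80] solved the isomorphism problem for finitely generated nilpotent groups, and Segal [Se90] solved it for virtually polycyclic groups. Segal has recently solved the profinite isomorphism problem for the latter class [Se26]. In contrast, the isomorphism problem is undecidable for finitely presented solvable groups of derived length 3 [BGS].

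Groups of finite rank lie between these classes. By Kropholler's theorem [Kr], a finitely generated solvable group has finite rank exactly when it has no section $C_p\wr\mathbb Z$. For such groups, Cannonito and Robinson [CR] settled the word problem. In the linear case, Kopytov [Ko] solved the membership problem, and Detinko, Flannery and O'Brien [DFO] computed the Hirsch length and decided whether a subgroup has finite index. As far as we know, the isomorphism problem has remained open, even for torsion-free groups.

### New results

**Theorem A.** There is an algorithm which, given finite presentations of two virtually solvable groups of finite rank, decides whether the groups are isomorphic.

The input consists of the presentations alone. No bound on the rank or derived length is needed, and the groups need not be residually finite.

**Theorem B.** There is an algorithm which, given two finite sets of invertible matrices over number fields, each generating a virtually solvable group, decides whether the two groups are abstractly isomorphic.

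Theorem A covers, for example, all ascending HNN extensions of polycyclic groups, and all finitely presented solvable groups with no section $C_p\wr\mathbb Z$. Up to isomorphism, the groups in Theorem B are exactly the finitely generated linear groups of finite rank [DFO, §§1–2]. We claim no complexity bounds.

The polycyclic case reduces to orbit problems for arithmetic groups. Grunewald and Segal also solved orbit problems for $S$-arithmetic groups [GS85], but the groups that arise here are more general. For example, the automorphism group of the module $\mathbb Z[i,1/(2+i)]$ involves only one of the two primes above 5. See [DP] for the failure of $S$-arithmeticity of automorphism groups in this class. In Theorem A there may also be infinite torsion subgroups, which no linear representation sees faithfully. The following theorem handles both difficulties.

**Theorem C.** There is an algorithm with the following input: an integer $n$, a finite nonempty set $S$ of primes, and for each $p\in S$ a parameter-free formula in the language of rings defining a set $\Omega_p\subseteq \mathrm{GL}_n(\mathbb Q_p)$ that is empty or a coset of a subgroup. It decides whether some element of $\mathrm{GL}_n(\mathbb Z[1/S])$ lies in every $\Omega_p$.

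### Sources of the method

We start from the key idea of [DFO, §3]. One enlarges a finitely generated subgroup of an infinitely generated nilpotent normal subgroup by conjugation, and uses equality of Hirsch lengths to certify that it is large enough. Lemma 5.1 uses this to determine the normal subgroup at all but finitely many primes. A similar stopping rule, for double cosets, drives Theorem C; that argument also resembles Kneser's neighbour method for lattices.

At the remaining primes we use the tensor $p$-completion of Kropholler and Lorensen [KL], and show that it has a computable first-order description. Equations of the form (5.1) appear in [Se26]. Arithmetic groups were combined with $p$-adic conditions for a related abelian problem in [BJKR].

## 2. Results we quote

"Definable" means definable without parameters, by a formula that we can compute.

**(T1)** The first-order theory of $\mathbb Q_p$ is decidable, uniformly in $p$, and $\mathbb Z_p$ is definable. The algebraic numbers in $\mathbb Q_p$ form an elementary substructure [AK, PrR]. Every definable set is a finite union of sets $V(\mathbb Q_p)\cap O$, with $V$ Zariski closed and $O$ $p$-adically open [Mac]. We also use effective quantifier elimination over $\overline{\mathbb Q}$.

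**(T2)** Given a principal congruence subgroup $\Delta\le\mathrm{GL}_n(\mathbb Z)$, a rational representation of $\mathrm{GL}_n$ over $\mathbb Q$, and two rational vectors, one can decide whether the vectors lie in the same $\Delta$-orbit [GS80, Algorithm A].

**(T3)** Let $A\le \mathrm{GL}_n$ be a $\mathbb Q$-group. Put $A_S=\prod_{p\in S}A(\mathbb Q_p)$ and $\Gamma=A\cap\mathrm{GL}_n(\mathbb Z[1/S])$. Then $\Gamma\backslash A_S/K_0$ is finite for every compact open subgroup $K_0$ (Borel). If $A$ is unipotent, then $\Gamma$ is dense in $A_S$. See [PlR, Theorem 5.1 and §7.1].

**(T4)** Let $\mathbf G$ be simply connected and almost $\mathbb Q_p$-simple, with $\mathbf G(\mathbb Q_p)$ noncompact. Every proper open subgroup of $\mathbf G(\mathbb Q_p)$ is compact and is not normal. This follows from theorems of Tits and Platonov; see [Pr] and [PlR, §7.2]. The Cartan decomposition [Ti] gives $\mathbf G(\mathbb Q_p)=C\Lambda C$, with $C$ compact and $\Lambda$ a finitely generated free abelian subgroup of a torus.

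**(T5)** If $G$ is finitely generated, virtually solvable and of finite rank, then $\mathrm{Fitt}(G)$ is nilpotent and $G/\mathrm{Fitt}(G)$ is virtually abelian. If $\Phi\trianglelefteq H$ and both $\Phi$ and $H/[\Phi,\Phi]$ are nilpotent, then $H$ is nilpotent (Hall). See [LR].

**(T6)** One can compute the lattice of multiplicative relations among finitely many nonzero algebraic numbers [Mas]. For finitely generated nilpotent groups, one can compute the Hirsch length, the torsion subgroup, indices of subgroups, and the Mal'cev Lie algebra with the logarithms of the generators [GS80, Si].

**(T7)** Membership in a solvable subgroup of $\mathrm{GL}_n(\mathbb Q)$, given by finitely many generators, is decidable [Ko]. A finitely generated virtually solvable $G\le\mathrm{GL}_n(\mathbb Q)$ has finite rank. One can compute $h(G)$, and a torsion-free, unipotent-by-abelian normal congruence subgroup $G_\rho$ [DFO, §§2 and 4.4].

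## 3. Proof of Theorem C

A *$\mathbb Q$-coset* is a subvariety $X\subseteq\mathrm{GL}_n$, defined over $\mathbb Q$, that is a coset of an algebraic subgroup over $\overline{\mathbb Q}$. It need not have a rational point. The groups $XX^{-1}$ and $X^{-1}X$ are defined over $\mathbb Q$ and are computable from $X$.

For $e\ge1$ put $\mathcal K_e=\prod_{p\in S}(1+p^eM_n(\mathbb Z_p))$. Embed $\mathrm{GL}_n(\mathbb Z[1/S])$ diagonally in $\prod_{p\in S}\mathrm{GL}_n(\mathbb Q_p)$.

**Lemma 3.1.** Given a $\mathbb Q$-coset $Z$, an integer $e\geq 1$, and $a,b\in\prod_{p\in S}\mathrm{GL}_n(\mathbb Q)$, one can decide whether $Z\cap\mathrm{GL}_n(\mathbb Z[1/S])$ meets $b\mathcal K_ea^{-1}$.

*Proof.* Since $\mathbb Z$ is a principal ideal domain, we can write $a=a_0k$ and $b=b_0k'$, with $a_0,b_0\in\mathrm{GL}_n(\mathbb Z[1/S])$ and $k,k'\in\prod\mathrm{GL}_n(\mathbb Z_p)$. We then seek an element of $\mathrm{GL}_n(\mathbb Z)\cap b_0^{-1}Za_0$ congruent to $k'k^{-1}$ modulo $m=\prod_{p\in S}p^e$.

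If this residue has determinant other than $\pm1$, there is none. Otherwise lift it to $\mathrm{GL}_n(\mathbb Z)$ and translate. It remains to decide whether a given $\mathbb Q$-coset $Z'$ meets the principal congruence subgroup of level $m$.

Let $B=Z'^{-1}Z'$. Let $W_{Z'}$ and $W_B$ be the spaces of polynomials of degree at most $D$ in the matrix entries that vanish on $Z'$ and $B$. Take $D$ large enough that they define these varieties. Under the action $(f\cdot g)(x)=f(gx)$, we have $W_{Z'}\cdot g=W_B$ if and only if $g\in Z'$.

Let $v,v'$ be primitive integral Plücker vectors of the two spaces. For $g\in\mathrm{GL}_n(\mathbb Z)$ the condition becomes $v\cdot g=\pm v'$. Apply (T2). ∎

For $g\in\mathrm{GL}_n(\mathbb Q_p)$ put $\ell(g)=\log_p\max(\|g\|,\|g^{-1}\|)$, where $\|\cdot\|$ is the largest absolute value of an entry. This function takes nonnegative integer values. It is symmetric and subadditive, and its sublevel sets are compact and open.

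**Lemma 3.2.** Let $R\le\mathrm{GL}_n$ be a $\mathbb Q_p$-group with $R^\circ$ reductive, and let $H$ be an open subgroup of $R(\mathbb Q_p)$. There is a compact set $C\subseteq H$ such that for each $g\in H$, some $c\in C$ satisfies $gc=1$ or $\ell(gc)<\ell(g)$.

*Proof.* Take a central isogeny $T\times\prod\mathbf G_i\to R^\circ$, with $T$ a torus and each $\mathbf G_i$ simply connected and almost $\mathbb Q_p$-simple. Its image on $\mathbb Q_p$-points has finite index. Let $\tilde H$ be the preimage of $H$ in the $\mathbb Q_p$-points of the source.

Suppose the projection of $\tilde H$ to $\mathbf G_i(\mathbb Q_p)$ is noncompact. By (T4) it is surjective. Then $\tilde H\cap\mathbf G_i(\mathbb Q_p)$ is open and normal in $\mathbf G_i(\mathbb Q_p)$, so it is the whole group. Consequently
$$(\tilde H\cap T(\mathbb Q_p))\times\prod_i(\tilde H\cap\mathbf G_i(\mathbb Q_p))$$
has finite index in $\tilde H$, and each factor in the last product is compact or all of $\mathbf G_i(\mathbb Q_p)$. The first factor is the product of a compact group and a finitely generated free abelian group.

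By (T4), therefore, $H=C_1\Lambda C_1$. Here $C_1\subseteq H$ is compact, and $\Lambda\cong\mathbb Z^m$ maps to $H$ as a group of commuting semisimple matrices. We suppress this map from the notation.

For $\lambda\in\Lambda$, let $|\lambda|$ be the maximum of $|v_p(\xi)|$ over the eigenvalues $\xi$ of $\lambda$. This extends to a seminorm on $\Lambda\otimes\mathbb R$. Every point of that space is within some fixed distance $\delta$ of $\Lambda$. By simultaneous diagonalization, there is $b$ with $\ell\le b$ on $C_1$ and $\bigl|\ell(\lambda)-|\lambda|\bigr|\le b$ on $\Lambda$. Fix $D>5b+\delta$.

Write $g=k\lambda k'$ with $k,k'\in C_1$. If $|\lambda|<D$, take $c=g^{-1}$. Otherwise choose $\mu\in\Lambda$ within $\delta$ of $D\lambda/|\lambda|$, and take $c=k'^{-1}\mu^{-1}$. Then
$$\ell(gc)\le 2b+|\lambda|-D+\delta<|\lambda|-3b\le\ell(g).$$
In both cases $\ell(c)\le D+\delta+3b$. Since $H$ is closed, the lemma follows. ∎

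**Proof of Theorem C.** By (T1) we may assume that every $\Omega_p$ is nonempty.

*Step 1: reduction to open subsets of a $\mathbb Q$-coset.* The Zariski closure $Y$ of $\Omega_p$ is a coset of an algebraic group. By (T1), the points of $\Omega_p$ with algebraic entries are $p$-adically dense in it. So $Y$ is defined over a number field inside $\mathbb Q_p$.

We claim that $\Omega_p$ is open in $Y(\mathbb Q_p)$. Write $\Omega_p=\bigcup (V_i(\mathbb Q_p)\cap O_i)$ as in (T1), with each piece Zariski dense in $V_i$. Some $V_i$ contains an irreducible component $Y_0$ of $Y$. The components of $Y$ are disjoint, so $Y_0(\mathbb Q_p)\cap O_i$ is a nonempty open subset of $Y(\mathbb Q_p)$ contained in $\Omega_p$. The claim follows by translation.

We can therefore find, by search, a coset $Y_p$ defined over a number field in $\mathbb Q_p$ such that $\Omega_p$ is an open subset of $Y_p(\mathbb Q_p)$. Each candidate can be tested by (T1), because an algebraic element of $\mathbb Q_p$ is defined by its minimal polynomial and an isolating ball.

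Let $X$ be the intersection of all Galois conjugates of all the $Y_p$. It is empty or a $\mathbb Q$-coset, and it contains every rational matrix lying in all the $\Omega_p$. Replace each $\Omega_p$ by $\Omega_p\cap X(\mathbb Q_p)$. If one of these is empty, answer no.

Otherwise put $A=XX^{-1}$ and $B=X^{-1}X$. Each $\Omega_p$ is now a left coset of the definable open subgroup $K_p=\Omega_p^{-1}\Omega_p$ of $B(\mathbb Q_p)$. Write
$$\Omega=\prod\Omega_p,\qquad K=\prod K_p,\qquad X_S=\prod X(\mathbb Q_p),\qquad \Gamma=A\cap\mathrm{GL}_n(\mathbb Z[1/S]).$$

*Step 2: generators modulo a unipotent group.* Given a $B$-stable flag of rational subspaces, let $\pi:B\to\mathrm{GL}_n$ be the action on the associated graded space, in a rational basis. Given $r\ge0$, let $C_p=\{c\in K_p:\ell(c)\le r\}$. Search for a flag and an integer $r$ such that, for each $p\in S$,
$$\forall g\in K_p\ \ \exists c\in C_p:\qquad \pi(gc)=1\quad\text{or}\quad\ell(\pi(gc))<\ell(\pi(g)).\tag{3.1}$$
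This is a first-order sentence, so it can be tested.

The search terminates. For a composition series, $\pi(B)^\circ$ is reductive and $\pi(K_p)$ is open in $\pi(B)(\mathbb Q_p)$. As $r$ grows, the open sets $\pi(C_p)$ exhaust $\pi(K_p)$. They therefore eventually contain the compact set of Lemma 3.2.

Put $C=\prod C_p$ and $V=\ker\pi$. Then $C=C^{-1}$, and $V$ is a normal unipotent $\mathbb Q$-subgroup of $B$. Descent using (3.1) gives
$$K\subseteq V_S\langle C\rangle.\tag{3.2}$$

*Step 3: a chain that stabilizes.* Find $e$ and a tuple $a$ of rational matrices such that $D_0=X_S\cap a\mathcal K_e$ is nonempty and contained in $\Omega$. Then $D_0=xK_0$ for some $x\in\Omega$, where $K_0=B_S\cap\mathcal K_e\le K$. Note that $K_0\subseteq C=K_0CK_0$.

Put $D_j=D_0C^j\subseteq\Omega$. This is a product of compact definable sets, and it is right $K_0$-invariant. So we can express it, by search, as a finite union of nonempty sets $X_S\cap b\mathcal K_e$ with $b$ a rational tuple. Each of these is a single $K_0$-coset.

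Two such cosets, given by $b$ and $b'$, lie in the same $\Gamma$-orbit exactly when $\Gamma$ meets $b'\mathcal K_eb^{-1}$. By Lemma 3.1 we can therefore test whether
$$\Gamma D_{j+1}=\Gamma D_j.\tag{3.3}$$
Since $X_S=A_Sx$, the set $\Gamma\backslash X_S/K_0$ is finite by (T3). Thus we find $j$ satisfying (3.3). Multiplying (3.3) repeatedly on the right by $C$ gives $\Gamma D_j=\Gamma x\langle C\rangle$.

*Step 4: $\Gamma\Omega=\Gamma D_j$.* Since $V$ is normal in $B$, the group $V'=yVy^{-1}$ is independent of $y\in X$. It is therefore a unipotent $\mathbb Q$-subgroup of $A$.

By (3.2), every element of $\Omega$ has the form $v'xc$ with $v'\in V'_S$ and $c\in\langle C\rangle$. By (T3), $v'=\gamma v''$ with $\gamma\in\Gamma$ and $v''$ in the open subgroup $(xc)K_0(xc)^{-1}$ of $A_S$. Hence $v'xc\in\Gamma xcK_0\subseteq\Gamma D_j$, as required.

Finally, $X\cap\mathrm{GL}_n(\mathbb Z[1/S])$ is invariant under left multiplication by $\Gamma$. So it meets $\Omega$ if and only if it meets $D_j$. Lemma 3.1 decides the latter. ∎

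## 4. Nilpotent groups at a prime

A *$\mathbb Z_p$-group* will mean a nilpotent group that is a directed union of finitely generated pro-$p$ groups, with its power operations $x\mapsto x^\lambda$ for $\lambda\in\mathbb Z_p$. *$\mathbb Z_p$-subgroups* and *$\mathbb Z_p$-homomorphisms* are those respecting these operations.

In a finitely generated nilpotent pro-$p$ group, the $\mathbb Z_p$-subgroups are the closed subgroups. Thus $\mathbb Z_p$-subgroups, and quotients by normal ones, are again $\mathbb Z_p$-groups. If $U$ is a unipotent $\mathbb Q$-group, then $U(\mathbb Q_p)$ is a $\mathbb Z_p$-group.

For a nilpotent group $N$, let $N_p$ be the direct limit of the pro-$p$ completions of its finitely generated subgroups [KL, §5]. The following facts are standard for finitely generated groups and pass to the limit.

- The functor $N\mapsto N_p$ is exact and commutes with the lower central series. On abelian groups it is $-\otimes\mathbb Z_p$.
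- The image of $N$ generates $N_p$ as a $\mathbb Z_p$-group. Every homomorphism from $N$ to a $\mathbb Z_p$-group extends uniquely to a $\mathbb Z_p$-homomorphism on $N_p$.
- Suppose $h(N)<\infty$. Let $T$ be the torsion subgroup of $N$, and let $U(\mathbb Q)$ be the Mal'cev completion of $N/T$. The natural map $N_p\to U(\mathbb Q_p)$ has open image, and its kernel is the $p$-primary component of $T$.

We write $x\mapsto\bar x$ for the maps to $U(\mathbb Q)$ and $U(\mathbb Q_p)$.

**Lemma 4.1.** If $h(N)<\infty$ and $T$ has only finitely many nontrivial primary components, then the natural map
$$N\longrightarrow\Bigl\{(x,(y_p))\in U(\mathbb Q)\times\prod_pN_p:\ \bar y_p=x\text{ for all }p\Bigr\}$$
is an isomorphism.

*Proof.* An element of the kernel is a torsion element with trivial primary components, so the map is injective.

Let $(x,(y_p))$ lie in the target. For each $p$ there is a finitely generated $L\le N/T$ with $x\in L_p$. Then $\langle L,x\rangle_p=L_p$. Exactness along a subnormal series shows that $|\langle L,x\rangle:L|$ is finite and prime to $p$. So the ideal $\{m\in\mathbb Z:x^m\in N/T\}$ lies in no $p\mathbb Z$, and $x\in N/T$.

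Lift $x$ to $N$. For each $p$, the lift differs from $y_p$ by an element of the $p$-primary component of $T$. Correct it by the product of these elements. ∎

The next lemma lets us quantify over subgroups and homomorphisms in first-order formulas.

**Lemma 4.2.** Let $U$ be a unipotent $\mathbb Q$-group of dimension $d$. Every $\mathbb Z_p$-subgroup $P\le U(\mathbb Q_p)$ has the form
$$P=\exp(I_1v_1)\cdots\exp(I_dv_d),$$
with $v_j\in\mathrm{Lie}(U)\otimes\mathbb Q_p$ (possibly zero) and $I_j\in\{\mathbb Z_p,\mathbb Q_p\}$.

*Proof.* Recall that a $\mathbb Z_p$-submodule of $\mathbb Q_p^m$ is the direct sum of a subspace and a finitely generated free module.

Let $Z$ be a one-dimensional central subgroup of $U$, and apply induction to the image of $P$ in $U/Z$. Each factor $\exp(\mathbb Z_pv)$ lifts to $P$. For a factor $\exp(\mathbb Q_pv)$ with $v\ne0$, the preimage in $U(\mathbb Q_p)$ is a two-dimensional vector group. Its intersection with $P$ is a submodule mapping onto $\mathbb Q_p$, so it contains a line mapping onto $\mathbb Q_p$. Thus this factor also lifts.

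The last factor is $P\cap Z(\mathbb Q_p)$. ∎

So the $\mathbb Z_p$-subgroups of $U(\mathbb Q_p)$ are coded by tuples of fixed length over $\mathbb Q_p$. The set of valid codes and the membership relation are definable.

A *section* of $U(\mathbb Q_p)$ is a quotient $P/R$ of $\mathbb Z_p$-subgroups, coded by a pair of codes. A $\mathbb Z_p$-homomorphism $P/R\to P'/R'$ is coded by the preimage of its graph in $P\times P'$, which is a $\mathbb Z_p$-subgroup of $(U\times U')(\mathbb Q_p)$. We obtain:

> **Coding principle.** For given unipotent $\mathbb Q$-groups, first-order formulas over $\mathbb Q_p$ can quantify over their sections, over elements and $\mathbb Z_p$-subgroups of these sections, and over $\mathbb Z_p$-homomorphisms between them.

For a $\mathbb Z_p$-group $M$, let $h_p(M)$ be the sum of the $\mathbb Z_p$-ranks of the factors in a central series of $\mathbb Z_p$-subgroups. This is additive in extensions, and $h_p(N_p)=h(N)$.

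Fix a central series $(U_j)$ of $U$ with one-dimensional factors. Then $h_p(P)$ is the number of $j$ with $P\cap U_j\ne P\cap U_{j+1}$. Hence "$h_p(P/R)=h$" is a first-order condition.

## 5. Lifting an isomorphism of quotients

In this section $G$ is generated by $g_1,\dots,g_r$ with $r\ge1$, and $N\trianglelefteq G$ is nilpotent of finite rank. We call $(G,N)$ *effective* if the following data are available.

**(E1)** A recursive enumeration of the relators of $G$, a finite presentation $G/N=\langle g_1,\dots,g_r\mid w_1,\dots,w_s\rangle$, and a bound $c\ge1$ on the class of $N$.

**(E2)** An algorithm that, for each prime $p$, gives a unipotent $\mathbb Q$-group and a formula defining a nonempty set of codes of tuples $(M;\sigma_1,\dots,\sigma_r;\nu_1,\dots,\nu_s)$. Here $M$ is a section, the $\sigma_i$ are $\mathbb Z_p$-automorphisms of $M$, and $\nu_j\in M$. Each such tuple must be isomorphic to $N_p$, equipped with the actions of the $g_i$ and the images of the $w_j$.

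By the end of Section 4 and (T1), one can compute $h(N)$ from (E2).

**Lemma 5.1.** From (E1) and $h(N)$, one can compute:

1. the Mal'cev Lie algebra $\mathfrak n$ of $N$, with a basis $e_1,\dots,e_h$;
2. the actions of the $g_i$ on $\mathfrak n$, and the vectors $\log\bar w_j$;
3. a finite set of primes outside which $N_p$ maps isomorphically onto $\exp(\bigoplus\mathbb Z_pe_i)$.

*Proof.* We adapt [DFO, §3.2]. Let $Y$ be a finite set of conjugates of the words $w_j$ that contains all the $w_j$. Put
$$Y^+=Y\cup\{y^{g_i^{\pm1}}:y\in Y,\ 1\le i\le r\}.$$
A finite set of relations among $Y^+$ that hold in $G$ presents a group $B$ in the variety of nilpotent groups of class at most $c$. Let $B_0\le B$ be generated by $Y$. Search for such data with
$$h(B)=h(N),\qquad |B:B_0|<\infty.$$
These conditions are decidable by (T6).

Suitable data exist. Choose $Y$ with $h(\langle Y\rangle)=h(N)$, and take a full presentation of $\langle Y^+\rangle$. The two groups have equal Hirsch length, so the index is finite.

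Now take any data that pass the test. Let $L\le L^+$ be the images of $B_0\le B$ in $N$. If $p\nmid|B:B_0|$, then $L_p=L_p^+$. Thus $L_p$ is invariant under every $g_i^{\pm1}$. It contains the images of the $w_j$, so $L_p=N_p$.

In particular $h(L^+)=h(N)=h(B)$, so $B\to L^+$ has finite kernel. Therefore $B$ and $N$ have the same Mal'cev Lie algebra. Also $B_p=N_p$ whenever $p\nmid|B:B_0|\cdot|\mathrm{Tor}(B)|$.

The logarithms of the elements of $Y$ generate $\mathfrak n$, and their images under $g_i$ are known. This gives (1) and (2).

Choose the $e_i$ among the logarithms of elements of $B$. Exclude the primes $p\le c$, and those dividing a denominator of a structure constant or of the logarithm of a generator of $B$. For the remaining primes, the Lazard correspondence shows that the closure of the image of $B$ is $\exp(\bigoplus\mathbb Z_pe_i)$. This gives (3). ∎

In particular, Lemma 4.1 applies to $N$.

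**Proposition 5.2.** Given effective pairs $(G,N)$ and $(G',N')$ and an isomorphism $\theta:G/N\to G'/N'$, one can decide whether $\theta$ is induced by an isomorphism $G\to G'$ carrying $N$ onto $N'$.

*Proof.* Choose $t_i\in G'$ lifting $\theta(g_iN)$. The required isomorphisms correspond, through $g_i\mapsto t_iz_i$, to tuples $(\alpha,z_1,\dots,z_r)$ in which $\alpha:N\to N'$ is an isomorphism, $z_i\in N'$, and
$$\alpha(x^{g_i})=\alpha(x)^{t_iz_i},\qquad \alpha(w_j)=w_j(t_1z_1,\dots,t_rz_r)\tag{5.1}$$
for all $x$, $i$ and $j$.

The right side of the second equation is $w_j(t_1,\dots,t_r)$ times an explicit product of $G'$-conjugates of the $z_i^{\pm1}$. By search, we can write $w_j(t_1,\dots,t_r)$ as a product of conjugates of the $w_l'^{\pm1}$.

The equations therefore also make sense for a $\mathbb Z_p$-isomorphism $\alpha:N_p\to N'_p$ and elements $z_i\in N'_p$. Call a tuple satisfying them in this sense a *$p$-solution*.

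Let $G_p$ be the quotient of $G\ltimes N_p$ that identifies each element of $N$ with its image in $N_p$. It is an extension of $N_p$ by $G/N$. The $p$-solutions correspond to the isomorphisms $\varphi:G_p\to G'_p$ that induce $\theta$ and restrict to $\mathbb Z_p$-isomorphisms $N_p\to N'_p$.

*Linearization.* Apply Lemma 5.1 to both pairs, with a common class bound $c$. Let $\mathcal A$ be the enveloping algebra of $\mathfrak n$ modulo the $(c+1)$st power of its augmentation ideal. It is finite-dimensional, contains $\mathfrak n$, and is spanned by $U(\mathbb Q)=\exp\mathfrak n$. Choose a basis consisting of $1$, the $e_i$, and further monomials in the $e_i$.

Define $\mathcal A'$ in the same way. If the dimensions differ, answer no. Otherwise put $n=r\dim\mathcal A$.

Let $S$ be a finite nonempty set of primes containing the exceptional primes of Lemma 5.1, the primes at most $c$, and the primes in the denominators of the structure constants of $\mathcal A$ and $\mathcal A'$. For $p\notin S$, let $\mathcal A_p$ be the $\mathbb Z_p$-span of the chosen basis. It is the $\mathbb Z_p$-algebra generated by $\log N_p$, and
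$$N_p=U(\mathbb Q_p)\cap\mathcal A_p.\tag{5.2}$$
The same holds for $N'$.

For any prime $p$, the map $\alpha$ of a $p$-solution induces a $\mathbb Z_p$-isomorphism between open subgroups of $U(\mathbb Q_p)$ and $U'(\mathbb Q_p)$. This is continuous, so near the identity it is given by a Lie algebra isomorphism. By uniqueness of roots, it is given by that isomorphism everywhere. Extend the latter to an algebra isomorphism $\bar\alpha:\mathcal A\otimes\mathbb Q_p\to\mathcal A'\otimes\mathbb Q_p$, and define
$$m(\varphi)=\mathrm{diag}(m_1,\dots,m_r)\in\mathrm{GL}_n(\mathbb Q_p),\qquad m_i(a)=\bar z_i\,\bar\alpha(a).$$
The image of $N_p$ spans $\mathcal A\otimes\mathbb Q_p$, so $m_i$ is characterized by
$$m_i(\bar x)=\overline{z_i\alpha(x)}=\overline{t_i^{-1}\varphi(g_ix)}\qquad(x\in N_p).\tag{5.3}$$

Let $\Omega_p$ be the set of all the matrices $m(\varphi)$. By (5.3),
$$m(\varphi_1\varphi_2^{-1}\varphi_3)=m(\varphi_1)m(\varphi_2)^{-1}m(\varphi_3).$$
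Hence $\Omega_p$ is empty or a coset.

It is also definable. The natural map $N_p\to U(\mathbb Q_p)$ is the unique $G$-equivariant $\mathbb Z_p$-homomorphism sending each $w_j$ to $\bar w_j$. So (E2) and the coding principle express the existence of a tuple satisfying (5.1) and (5.3).

*Claim: $\theta$ lifts if and only if some $m\in\mathrm{GL}_n(\mathbb Z[1/S])$ lies in $\Omega_p$ for every $p\in S$.*

A lift gives a $p$-solution for every $p$, all with the same rational matrix $m$. For $p\notin S$, the map $\bar\alpha$ carries $\mathcal A_p$ onto $\mathcal A'_p$, and each $\bar z_i$ is a unit of $\mathcal A'_p$. So $m\in\mathrm{GL}_n(\mathbb Z[1/S])$.

Conversely, suppose $m$ is given. For each $p\in S$ choose a $p$-solution with matrix $m$. The data
$$\bar z_i=m_i(1),\qquad \bar\alpha(a)=\bar z_1^{-1}m_1(a)$$
are rational and independent of $p$. They solve (5.1) for $U(\mathbb Q)$ and $U'(\mathbb Q)$, and hence over every $\mathbb Q_p$.

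For $p\notin S$ we have $m\in\mathrm{GL}_n(\mathbb Z_p)$. By (5.2), $\bar z_i\in N'_p$. It follows that $\bar\alpha(\mathcal A_p)=\mathcal A'_p$, and so $\bar\alpha(N_p)=N'_p$.

We now have a $p$-solution for every prime, all compatible with one rational solution. By Lemma 4.1 they define an isomorphism $\alpha:N\to N'$ and elements $z_i\in N'$. The equations (5.1) hold because they hold in each coordinate.

This proves the claim, and Theorem C completes the proof. ∎

## 6. Reduction to finitely many isomorphisms of quotients

A *frame* on a finitely generated group $G$ is a pair $(G_0,\mathcal X)$ such that:

- $G_0$ is a normal subgroup of finite index;
- $\mathcal X$ is a finite $G$-invariant set of homomorphisms $G_0\to\overline{\mathbb Q}^{\times}$;
- the *kernel* $N=\{g\in G_0:\chi(g)=1\text{ for all }\chi\in\mathcal X\}$ is nilpotent.

A frame is given by the map $G\to G/G_0$ and the values of the characters on Schreier generators of $G_0$. An isomorphism $\varphi:G\to G'$ is *framed* if $\varphi(G_0)=G_0'$ and $\mathcal X'\circ\varphi=\mathcal X$.

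The group $Q_0=G_0/N$ is an explicitly generated subgroup of $(\overline{\mathbb Q}^{\times})^{\mathcal X}$. By (T6) we can compute its structure. We can then compute $Q=G/N$ as an extension of $Q_0$ by $G/G_0$, and hence a finite presentation of $Q$ on the generators of $G$.

**Proposition 6.1.** Given two framed groups whose pairs $(G,N)$ and $(G',N')$ are effective, one can decide whether there is a framed isomorphism between them.

*Proof.* A framed isomorphism induces an isomorphism $\theta_0:Q_0\to Q_0'$ that is the restriction of a permutation of coordinates. By (T6) we can list all such $\theta_0$. We can also list all isomorphisms $\bar\theta:G/G_0\to G'/G'_0$. Keep the pairs $(\theta_0,\bar\theta)$ that respect the conjugation actions.

Fix such a pair, and transversals $(b_\sigma)$ of $Q_0$ in $Q$ and $(b'_\sigma)$ of $Q_0'$ in $Q'$. An isomorphism $Q\to Q'$ inducing the pair is given by $b_\sigma\mapsto b'_{\bar\theta(\sigma)}y_\sigma$, where the $y_\sigma\in Q'_0$ satisfy an explicit finite system of linear equations.

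The solution set is empty or a coset of $Z^1(G/G_0,Q'_0)$. Changing a solution by a coboundary composes the isomorphism with an inner automorphism of $Q'$. Since $H^1(G/G_0,Q'_0)$ is finite, integer linear algebra gives finitely many representatives modulo coboundaries.

Inner automorphisms of $Q'$ lift to framed automorphisms of $G'$. So a framed isomorphism exists if and only if one of the finitely many representatives lifts. Apply Proposition 5.2. ∎

For a finitely generated group $G$, let $G(k)$ be the intersection of the kernels of all homomorphisms $G\to\mathrm{Sym}(k)$. These subgroups have finite index and are preserved by isomorphisms. Every subgroup of finite index contains $G(k)$ for all large $k$.

## 7. Proof of Theorem B

By restriction of scalars, assume that $G$ and $G'$ consist of rational matrices. Compute congruence subgroups $G_\rho$ and $G'_\rho$ as in (T7), and choose $k$ at least as large as both indices. Then $G(k)\le G_\rho$ and $G'(k)\le G'_\rho$. We describe the construction for $G$; the same one is applied to $G'$.

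*Computing $G(k)$.* Let $F$ be free on the generators of $G$, and let $\psi:F\to\mathrm{Sym}(k)$ be a homomorphism. Let $H$ be the image of $\ker\psi$ in $G$. Then $\psi$ factors through $G$ exactly when no representative of a nontrivial coset of $\ker\psi$ maps into $H$.

This is decidable by (T7), since we can compute generators and a transversal for the solvable subgroup $H\cap G_\rho$ of $H$. So we can compute $G_0=G(k)$.

*The frame.* The group $D=[G_0,G_0]$ is unipotent. Its Mal'cev Lie algebra $\mathfrak d$ is the smallest $G_0$-invariant matrix Lie algebra containing the logarithms of the commutators of the generators of $G_0$. We compute it by an ascending chain of subspaces.

The normal subgroup $D$ acts unipotently on $\mathfrak d$. So the composition factors of the $G_0$-module $\mathfrak d\otimes\overline{\mathbb Q}$ are one-dimensional. Compute the set $\mathcal X$ of their characters, and let $N$ be the common kernel.

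The group $N$ contains $D$ and acts unipotently on $\mathfrak d$. The subspaces $\mathfrak d_0=\mathfrak d$ and $\mathfrak d_{i+1}=[\mathfrak d_i,N]$ are ideals that descend to zero. Then $N$ centralizes $N/D$ and the factors of the series $D\cap\exp\mathfrak d_i$. Hence $N$ is nilpotent of class at most $1+\dim\mathfrak d$.

Thus $(G_0,\mathcal X)$ is a frame. It depends only on $k$ and the abstract group $G$. Consequently every isomorphism $G\to G'$ is framed.

*Effectiveness.* Matrix multiplication lets us enumerate the relators of $G$, so we have (E1). We compute $h(N)=h(G)-h(G/N)$ by (T7), and apply Lemma 5.1.

Since $N$ is torsion-free, $N_p$ embeds in $U(\mathbb Q_p)$. It is the smallest $\mathbb Z_p$-subgroup that contains the $\bar w_j$ and is invariant under the $g_i^{\pm1}$. By the coding principle, this description is first-order, which gives (E2).

Proposition 6.1 now decides whether $G\cong G'$. ∎

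## 8. Proof of Theorem A

### 8.1 Relative presentations

**Proposition 8.1.** Let $G=F/R$ be a framed group of finite rank, where $F$ is free of finite rank. Let $N$ be the kernel of the frame and $\tilde N$ its preimage in $F$. Suppose we are given $c\geq 1$ and words $\rho_1,\dots,\rho_q$ such that
$$R=\langle\!\langle\rho_1,\dots,\rho_q\rangle\!\rangle\,\gamma_{c+1}(\tilde N).$$
Then one can compute data making $(G,N)$ effective.

The difficulty is that $N$ may have infinite torsion. We will characterize $N_p$ by a universal property among the sections of one unipotent group.

First we choose a convenient presentation of $Q=G/N$. Write $Q_0$ as a direct product of cyclic groups $\langle a_i\rangle$, and choose a transversal $(b_\sigma)$ containing $1$. Collection to the normal form $b_\sigma a_1^{n_1}\cdots a_m^{n_m}$ gives a finite complete rewriting system for $Q$.

Add the original generators as extra letters, each with a rule rewriting it to its normal form. By Tietze transformations, we may assume that the letters are exactly the free generators $g_1,\dots,g_r$ of $F$. Write the rules as $u_j\to v_j$, and put $w_j=v_j^{-1}u_j$. We now have (E1).

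The next lemma is a form of the usual consistency test for group extensions.

**Lemma 8.2.** One can compute finitely many equations in the $F$-translates of variables $\nu_1,\dots,\nu_s$ with the following property. Let $F$ act on a group $M$, let $\nu_j\in M$, and put
$$E=(F\ltimes M)/\langle\!\langle w_j\nu_j^{-1}:1\le j\le s\rangle\!\rangle.$$
Then $M\to E$ is injective if and only if the equations hold and each $w_j$ acts on $M$ as conjugation by $\nu_j$.

*Proof.* In the monoid $\{g_1,\dots,g_r\}^*\ltimes M$, consider the reductions
$$xu_jy\cdot\mu\ \longrightarrow\ xv_jy\cdot\nu_j^{\,y}\mu.$$
They terminate because the original system does. For each critical overlap $y$ of two rules, reduce $y\cdot1$ in the two ways to $y_0\cdot\mu_1$ and $y_0\cdot\mu_2$, with $y_0$ irreducible. Record the equation $\mu_1=\mu_2$. All the stated conditions are clearly necessary.

Suppose they hold. The condition on the action says that $\nu_j\mu^{u_j}=\mu^{v_j}\nu_j$ for all $\mu\in M$. This makes the reductions compatible with multiplication on both sides, and makes disjoint reductions commute. The recorded equations resolve overlapping reductions.

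By Newman's lemma, normal forms are unique, so $M$ embeds in the quotient monoid. Each letter has a right inverse in that monoid, since $Q$ is a group. The monoid is therefore a group, and by its presentation it is $E$. ∎

**Lemma 8.3.** One can compute a unipotent $\mathbb Q$-group $U^\flat$ of class at most $c$ such that, for every $p$, the group $N_p$ is isomorphic to a section of $U^\flat(\mathbb Q_p)$.

*Proof.* Let $y_1,\dots,y_e$ be the conjugates of the $w_j$ by a transversal of $G_0$. They generate $N^{\mathrm{ab}}$ as a module over the Noetherian ring $\mathbb ZQ_0$. The torsion subgroup of $N^{\mathrm{ab}}$ therefore has finite exponent. It also has finite rank, so it is finite.

There is a primitive polynomial $f\in\mathbb Z[T]$, with $f(0)\ne0$, such that every $f(a_i)$ annihilates $N^{\mathrm{ab}}$. Indeed, take the product of the primitive integral multiples of the characteristic polynomials of the $a_i$ on $N^{\mathrm{ab}}\otimes\mathbb Q$, and multiply by a suitable $T^u-1$.

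We can find such an $f$ by search, since the words representing elements of $[N,N]$ are recursively enumerable. By Gauss's lemma, $\mathbb Z[T^{\pm1}]/(f)$ is torsion-free of rank $\deg f$. Hence $N^{\mathrm{ab}}$ is a quotient of a torsion-free abelian group of rank
$$d=e(\deg f)^m.$$
It follows that $N^{\mathrm{ab}}\otimes\mathbb Z_p$ is a quotient of $I_1\oplus\dots\oplus I_d$, with each $I_j\in\{\mathbb Z_p,\mathbb Q_p\}$.

We lift each map $I_j\to N^{\mathrm{ab}}\otimes\mathbb Z_p$ through the lower central series of $N_p$. At each step the pullback is a central extension of $I_j$ by $J=(\gamma_iN/\gamma_{i+1}N)\otimes\mathbb Z_p$. It is abelian, because any two elements of $I_j$ are $\mathbb Z_p$-multiples of one element. So it is an extension of $\mathbb Z_p$-modules.

The module $J$ is a quotient of a tensor power of $N^{\mathrm{ab}}\otimes\mathbb Z_p$, and hence of some $\mathbb Q_p^a\oplus\mathbb Z_p^b$. Completeness gives $\mathrm{Ext}^1_{\mathbb Z_p}(\mathbb Q_p,\mathbb Z_p)=0$, and $\mathrm{Ext}^1$ is right exact over a principal ideal domain. So $\mathrm{Ext}^1_{\mathbb Z_p}(I_j,J)=0$, and the extension splits.

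We obtain $\mathbb Z_p$-homomorphisms $f_j:I_j\to N_p$. Their images generate $N_p$ modulo its commutator subgroup, and so they generate $N_p$.

Let $U^\flat$ correspond to the free nilpotent Lie algebra of class $c$ on $\xi_1,\dots,\xi_d$. Put $s_{jk}=1$ if $I_j=\mathbb Z_p$, and $s_{jk}=p^{-k}$ otherwise. The closed subgroup $P_k$ generated by the elements $\exp(s_{jk}\xi_j)$ is the free class-$c$ pro-$p$ group on them.

The maps $P_k\to N_p$ given by $\exp(s_{jk}\xi_j)\mapsto f_j(s_{jk})$ are compatible. They define a surjective $\mathbb Z_p$-homomorphism $\bigcup_kP_k\to N_p$. ∎

*Proof of Proposition 8.1.* Consider tuples $(M;\sigma;\nu)$ with $M$ a section of $U^\flat(\mathbb Q_p)$. Let $F$ act on $M$ through the $\sigma_i$. Call the tuple a *realization* if:

1. $M$ embeds in the group $E$ of Lemma 8.2;
2. every $\rho_l$ is trivial in $E$;
3. no proper $F$-invariant $\mathbb Z_p$-subgroup of $M$ contains all the $\nu_j$.

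These conditions are first-order. For (1), use Lemma 8.2. For (2), write each $\rho_l$ as a product of conjugates of the $w_j^{\pm1}$, which turns it into an equation in $M$. For (3), use the coding principle.

By Lemma 8.3, $N_p$ with its natural structure is isomorphic to a realization. In that case $E$ is the group $G_p$ from Proposition 5.2.

For any realization, the map $F\to E$ kills the $\rho_l$ and sends $\tilde N$ into $M$, which has class at most $c$. So it factors through $G$. We obtain an $F$-equivariant $\mathbb Z_p$-homomorphism $N_p\to M$ with $w_j\mapsto\nu_j$.

Call a realization *universal* if it has an equivariant $\mathbb Z_p$-homomorphism, respecting the $\nu_j$, to every realization. This is again first-order, and we have shown that $N_p$ is universal.

Any two universal realizations map to each other. By (3), both composites are the identity. So the universal realizations are exactly the copies of $N_p$. This gives (E2). ∎

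### 8.2 Canonical quotients

Let $G$ be a finitely presented virtually solvable group of finite rank. We can compute $G(k)$ and a finite presentation for it. Put
$$\mathcal X_k=\{\chi:G(k)\to\overline{\mathbb Q}^\times\ :\ \chi\ne1,\ H^1(G(k),\overline{\mathbb Q}_\chi)\ne0\}.$$

Let $W_k=[G(k),G(k)]^{\mathrm{ab}}\otimes\overline{\mathbb Q}$, a finite-dimensional module. For $\chi\ne1$, the cohomology of $G(k)^{\mathrm{ab}}$ with coefficients in $\overline{\mathbb Q}_\chi$ vanishes. Inflation–restriction then gives
$$H^1(G(k),\overline{\mathbb Q}_\chi)\cong\mathrm{Hom}_{G(k)}(W_k,\overline{\mathbb Q}_\chi).$$
Since $G(k)$ acts on $W_k$ through an abelian group, $\mathcal X_k$ is the set of nontrivial characters among the composition factors of $W_k$. In particular it is finite.

The finite presentation of $G(k)$ expresses membership in $\mathcal X_k$ by a first-order formula over $\overline{\mathbb Q}$ in the values of $\chi$ on the generators. So $\mathcal X_k$ is computable.

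Let $N_k\le G(k)$ be the common kernel of $\mathcal X_k$, and define
$$G^{[k]}=G/\gamma_{k+1}(N_k).$$
The pair $(G(k),\mathcal X_k)$ induces a frame on $G^{[k]}$, and Proposition 8.1 applies with $c=k$. Every isomorphism $G\to G'$ induces a framed isomorphism $G^{[k]}\to G'^{[k]}$.

**Lemma 8.4.** $G^{[k]}=G$ for all sufficiently large $k$.

*Proof.* Let $\Phi=\mathrm{Fitt}(G)$. By (T5), $\Phi^{\mathrm{ab}}$ is a finitely generated module over the Noetherian ring $\mathbb Z[G/\Phi]$. As in Lemma 8.3, its torsion subgroup is finite. For all large $k$, the group $G(k)$ centralizes this torsion subgroup and satisfies $[G(k),G(k)]\le\Phi$.

The space $\Phi^{\mathrm{ab}}\otimes\overline{\mathbb Q}$ is spanned by the image of the finite-index subgroup $\Phi\cap G(k)$. The subspace spanned by $[G(k),G(k)]$ is a quotient of $W_k$, and $G(k)$ acts trivially modulo this subspace. Hence $N_k$ acts unipotently on $\Phi^{\mathrm{ab}}\otimes\overline{\mathbb Q}$, and therefore nilpotently on $\Phi^{\mathrm{ab}}$.

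As $N_k\Phi/\Phi$ is abelian, $N_k\Phi/[\Phi,\Phi]$ is nilpotent. By Hall's criterion, $N_k\Phi$ is nilpotent, so $N_k\le\Phi$. If $k$ is also at least the class of $\Phi$, then $\gamma_{k+1}(N_k)=1$. ∎

### 8.3 The algorithm

Given finite presentations of $G$ and $G'$, run two procedures in parallel.

1. Search for mutually inverse homomorphisms between $G$ and $G'$. If they are found, answer yes.
2. For $k=1,2,\dots$, use Propositions 8.1 and 6.1 to decide whether there is a framed isomorphism $G^{[k]}\to G'^{[k]}$. If there is none for some $k$, answer no.

If $G\cong G'$, the first procedure stops and the second never does. If $G\not\cong G'$, the first never stops, and the second stops by Lemma 8.4. This proves Theorem A. ∎
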